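\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\vv}{\mathcal{V}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ann}{\operatorname{Ann}}
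\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}

\title[Klyachko models with coefficients]{Klyachko models with coefficients for all irreducible representations of $GL(n,\rr)$ and $GL(n,\cc)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every irreducible admissible representation of $GL(n,\rr)$ or $GL(n,\cc)$, unitary or not, has a Klyachko model with coefficients in a finite-dimensional representation of the symplectic group. The type of the model is unique and is determined by the annihilator variety. The model occurs with multiplicity one, in the sense of modules over the enveloping algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F\in\{\rr,\cc\}$ and write $G_n=GL(n,F)$. Let $\Irr(G_n)$ be the set of irreducible Casselman--Wallach representations of $G_n$. We identify a unitary representation with its space of smooth vectors. Given $n=r+2k$, put
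\[
H_{r,2k}=\left\{\begin{pmatrix}u&X\\0&h\end{pmatrix}: u\in N_r,\ X\in M_{r\times 2k}(F),\ h\in Sp(2k)\right\}.
\]
Here $N_r\subset G_r$ is the upper unitriangular group and $Sp(2k)\subset G_{2k}$ preserves the standard antidiagonal symplectic form. A non-trivial unitary character $\psi$ of $F$ gives a character $\phi_{r,2k}$ of $H_{r,2k}$, with value $\psi(u_{1,2}+\dots+u_{r-1,r})$ on the displayed matrix.

Let $\tau$ be an irreducible finite-dimensional representation of the real Lie group $Sp(2k)$, inflated to $H_{r,2k}$. A \emph{Klyachko form of type $(r,2k)$ with coefficients in $\tau$} on $\pi$ is a non-zero continuous element of
\[
\Hom_{H_{r,2k}}(\pi,\phi_{r,2k}\otimes\tau).
\]
For irreducible $\pi$, it realizes $\pi$ in the smooth sections of a vector bundle on $H_{r,2k}\backslash G_n$. The form is \emph{scalar} if $\tau$ is trivial, and then this realization is the usual Klyachko model.

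Over a finite field, each irreducible representation of $GL(n)$ occurs exactly once in the sum of the scalar models \cite{Kl}. Over a $p$-adic field the models were introduced by Heumos--Rallis \cite{HR}. Offen--Sayag proved existence for unitary representations \cite{OS1}, and uniqueness and disjointness in general \cite{OS2}. Ladder representations were treated by Mitra--Offen--Sayag \cite{MOS}.

To describe the Archimedean results, recall that the annihilator variety of $\pi\in\Irr(G_n)$ is the closure of a nilpotent orbit. (For $F=\cc$ it is a product of two copies of such a closure.) Let $\vv(\pi)$ be the transpose of the Jordan type of this orbit, and let
\[
r(\pi)=\text{the number of odd parts of }\vv(\pi).
\]
For unitary $\pi$ the partition $\vv(\pi)$ is the $SL(2)$-type \cite{GSa}. Gourevitch--Offen--Sahi--Sayag \cite{GOSS} proved that a unitary $\pi$ has a scalar form with $r=r(\pi)$, and a local proof was completed in \cite{GSS}. Disjointness of the scalar models is proved in \cite{AOS}, and uniqueness for $r=0$ in \cite{AS,Sa}. Gourevitch--Sayag \cite{GSy} gave a necessary condition for distinction in terms of the annihilator variety. It allows finite-dimensional coefficients, and they applied it to Klyachko models of arbitrary irreducible representations. As they note, \cite{GOSS} makes their condition sufficient in the unitary case.

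Unitarity cannot simply be dropped from the theorem of \cite{GOSS}. For $d\ge1$ the representation $\Sym^d(\cc^2)$ of $G_2$ has no scalar form of either type, and the only coefficient it admits is its own restriction to $Sp(2)$. Our first result says that, once coefficients are allowed, no hypothesis on $\pi$ is needed.

Let $\Sigma$ be the set of $\rr$-algebra embeddings $F\to\cc$. An infinitesimal character of $G_n$ is a family $\chi=(\chi^\iota)_{\iota\in\Sigma}$ of multisets of $n$ complex numbers. A \emph{matching $\mm$ of type $r$} of $\chi$ divides each $\chi^\iota$ into $r$ single entries and $k$ pairs $(a_i,a_i')$ with $a_i'-a_i\in\zz_{>0}$. Let $\tau(\mm)$ be the representation of $Sp(2k)$ whose highest weight at $\iota$ is the decreasing rearrangement of $(a_i'-a_i-1)_{i=1}^k$.

\begin{introthm}\label{thm:A}
Let $\pi\in\Irr(G_n)$ and $n=r+2k$.
\begin{enumerate}[(i)]
\item There exists $\tau$ with $\Hom_{H_{r,2k}}(\pi,\phi_{r,2k}\otimes\tau)\neq0$ if and only if $r=r(\pi)$.
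\item For $r=r(\pi)$ one can take $\tau=\tau(\mm_\pi)$, where $\mm_\pi$ is a matching of the infinitesimal character of $\pi$ that depends only on the annihilator of $\pi$.
\item If $\pi$ is parabolically induced from twists of irreducible unitary representations by arbitrary characters, then for $r=r(\pi)$ one can also take $\tau$ trivial.
\end{enumerate}
\end{introthm}

Part (iii) contains the theorem of \cite{GOSS}. The main point is part (i).

Differentiating a Klyachko form produces forms with other coefficients. Multiplicity one must therefore be formulated over the complexified Lie algebra $\fg$ of $G_n$. Let $\cK_r(\pi)$ be the space of continuous functionals on $\pi$ that are $H_{r,2k}$-finite, and on which the unipotent radical of $H_{r,2k}$ acts with generalized character $\phi_{r,2k}$. It contains the components of all forms of type $(r,2k)$, with all coefficients. It is a \emph{Klyachko module} for $\fg$ in the sense of Section \ref{sec:modules}.

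\begin{introthm}\label{thm:B}
Let $\pi\in\Irr(G_n)$. Then $\cK_r(\pi)=0$ for $r\ne r(\pi)$. For $r=r(\pi)$ the following hold.
\begin{enumerate}[(i)]
\item The module $\cK_r(\pi)$ has finite length and a unique irreducible submodule $L$. Moreover $L$ occurs only once as a composition factor.
\item Up to isomorphism, $L$ is the only irreducible Klyachko module, of any type, with annihilator $\Ann\pi$. The other composition factors of $\cK_r(\pi)$ have strictly larger annihilators.
\end{enumerate}
\end{introthm}

In particular, $\pi$ has a form whose components can be obtained by differentiation from any other Klyachko form on $\pi$. We do not determine all $\pi$ that have a \emph{scalar} form. Theorem \ref{thm:A} gives sufficient conditions, and Corollary \ref{cor:max} gives an exact criterion when $\Ann\pi$ is maximal.

The proof runs as follows. The functor $\cK_r$ commutes with translation functors. These act on the relevant Grothendieck groups as Chevalley generators of $\mathfrak{gl}_\infty$. By the theory of Chuang--Rouquier \cite{CR}, any irreducible object can be moved to one of highest weight, with control of multiplicities. We show that irreducible representations of highest weight are products of characters. For those we compute $\cK_r$ by meromorphic continuation and Bruhat theory.

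Several ingredients have precedents. The use of the $\fg$-module generated by an equivariant functional comes from \cite{Vo3,GSy}. The multiplicity-free decomposition \eqref{eq:model} below is the Schur--Weyl dual of the involution model for the symmetric group \cite{Kl,IRS}. Our count of highest weight objects is a form of the coherent continuation computations of Barbasch--Vogan \cite{BV}. The continuation argument adapts that of \cite{GOSS}.

\section{Preliminaries}

\subsection{Representations of $GL(n)$}\label{sec:notation}

We have $\fg=\fg_n=\bigoplus_{\iota\in\Sigma}\mathfrak{gl}_n(\cc)$. Let $\cU$ be its enveloping algebra and $\cZ$ the center of $\cU$. Put $\nu=|\det|_F$, where $|z|_\cc=z\bar z$. The trivial representation has infinitesimal character $\{\frac{n-1}2,\dots,\frac{1-n}2\}$ at each $\iota$, and twisting by $\nu^s$ adds $s$ to every entry.

Normalized parabolic induction is denoted by $\times$. For a unitary square-integrable $\delta$, let $U(\delta,t)$ be the Langlands quotient of $\nu^{(t-1)/2}\delta\times\dots\times\nu^{(1-t)/2}\delta$.

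We use the Langlands classification for $GL(n,D)$, $D=\rr,\cc,\hh$, in the following form (see \cite{BR} and \cite[Ch.~IV]{BW}).

\begin{enumerate}[(L1)]
\item The sum over $n$ of the Grothendieck groups is a polynomial ring under $\times$. Its generators are the essentially square-integrable representations. These are the irreducible representations of $D^\times$ and, for $D=\rr$, the twisted discrete series of $GL(2,\rr)$. The monomials are the classes of standard modules.
\item A standard module contains its Langlands quotient once. The exponents of its other constituents have strictly smaller Euclidean norm.
\end{enumerate}

We also use two standard facts on annihilator varieties (see \cite{GSa,Vo3}). Tensoring with a finite-dimensional representation preserves them. A product of characters of $G_{m_1},\dots,G_{m_t}$ has as annihilator variety the closure of the Richardson orbit, of Jordan type $(m_1,\dots,m_t)^t$.

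Let $\pi^*$ be the continuous dual of $\pi$, with the \emph{transposed} action
\[
(X\xi)(v)=\xi(\pi({}^tX)v),\qquad X\in\fg.
\]
Transposition extends to an anti-automorphism of $\cU$. It fixes $\cZ$ pointwise and preserves every primitive ideal, because primitive ideals are annihilators of irreducible highest weight modules \cite{Du}.

\begin{lemma}\label{lem:ann}
If $\pi\in\Irr(G_n)$, then every non-zero $\fg$-submodule $N\subset\pi^*$ has annihilator $\Ann\pi$.
\end{lemma}

\begin{proof}
Let $J=\Ann N$, and let $\pi_K$ be the Harish-Chandra module of $\pi$. Two-sided ideals of $\cU$ are stable under the connected complex group, hence under $G_n$. So ${}^tJ\,\pi_K$ is a $(\fg,K)$-submodule. It is proper, since $N$ vanishes on it and $\pi_K$ is dense. It is therefore zero, and $J\subset{}^t\!\Ann\pi=\Ann\pi$. The reverse inclusion is clear.
\end{proof}

\subsection{Klyachko modules}\label{sec:modules}

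Let $P=MU$ be the upper parabolic subgroup of type $(r,2k)$, with modular character $\delta_P$. Put $\fm=\fg_r\oplus\fg_{2k}$. The complexified Lie algebra of ${}^tH_{r,2k}$ is
\[
\fh=\fs\oplus\fn\oplus\fu,
\]
where the summands correspond to $Sp(2k)$, ${}^tN_r$ and ${}^tU$. Define a character of $\fh$ by $\phi(X)=d\phi_{r,2k}({}^tX)$.

For a $\fg$-module $N$, let $\Gamma_r(N)$ be the sum of the finite-dimensional $\fh$-stable subspaces on which $X-\phi(X)$ is nilpotent for all $X\in\fn\oplus\fu$. It is a $\fg$-submodule, since $\fn\oplus\fu$ acts nilpotently on $\fg$. We call $N$ a \emph{Klyachko module of type $r$} if $\Gamma_r(N)=N$. We define Klyachko modules for $\fm$ in the same way, using $\fs\oplus\fn$. A vector $v$ is \emph{scalar} if $Xv=\phi(X)v$ for all $X\in\fh$.

By definition $\cK_r(\pi)=\Gamma_r(\pi^*)$. As $H_{r,2k}$ is connected,
\begin{equation}\label{eq:forms}
\Hom_{H_{r,2k}}(\pi,\phi_{r,2k}\otimes\tau)\simeq\Hom_\fh(\phi\otimes\tau,\cK_r(\pi)).
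\end{equation}

We first describe Klyachko modules for $\fm$. For the factor $\fg_r$ we use the following results of Kostant \cite[\S\S3--4]{Ko2}.
\begin{itemize}
\item The universal module $Y_\chi$ with infinitesimal character $\chi$ generated by an $(\fn,\phi)$-eigenvector is irreducible.
\item If $V$ is finite-dimensional and algebraic, the composition factors of $Y_\chi\otimes V$ are the $Y_{\chi+\mu}$, where $\mu$ runs over the weights of $V$ with multiplicity.
\item Taking $(\fn,\phi)$-eigenvectors is exact on modules of finite length with composition factors of the form $Y_\chi$.
\end{itemize}

The $\fg_{2k}$-modules on which $\fs$ acts locally finitely are the $(\fg,K)$-modules of the group $GL(k,\hh)^\Sigma$. Those that are finitely generated and killed by an ideal of finite codimension in the center have finite length, by Harish-Chandra.

An irreducible representation of $\hh^\times$ is determined by its infinitesimal character $\{a,a'\}$. Here $a'-a$ is an arbitrary positive integer, equal to the dimension. By (L1), the irreducible modules for $GL(k,\hh)$ are thus indexed by multisets of $k$ pairs $(a_i,a_i')$. On the maximal compact subgroup, the standard module is induced from the representation $\bigotimes_i\Sym^{a_i'-a_i-1}(\cc^2)$ of $SU(2)^k$. Its minimal $K$-type therefore has extremal weight $(a_i'-a_i-1)_i$. This $K$-type occurs in the Langlands quotient \cite{Vo1}.

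A matching $\mm$ of type $r$ now defines an irreducible $\fm$-module
\[
S(\mm)=(Y\boxtimes Z)\otimes\delta_P^{1/2},
\]
with $Y$ given by the single entries and $Z$ by the pairs.

Every finitely generated Klyachko module for $\fm$ that is killed by an ideal of finite codimension in $\cZ(\fm)$ has finite length, with factors $S(\mm)$. To see this, choose a finite-dimensional generating subspace stable under the commuting actions of $\cZ(\fm)$, $\fn$ and $\fs$. Filter it so that $\cZ(\fm)$ and $\fn$ act by characters on the quotients. The resulting subquotients of the module are quotients of modules $Y_\chi\boxtimes Z'$ with $Z'$ of finite length.

Let $\fu$ act on $S(\mm)$ by zero, and set
\[
\Delta(\mm)=\cU\otimes_{\cU(\fm\oplus\fu)}S(\mm).
\]
Its infinitesimal character consists of all the entries of $\mm$. It is graded by the element $z=\diag(I_r,0)$, with $S(\mm)$ in lowest degree. Hence it has a unique irreducible quotient $L(\mm)$, and $L(\mm)^\fu=S(\mm)$. In particular,
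\begin{equation}\label{eq:lowest}
\begin{gathered}
\Hom_\fh(\phi\otimes\tau(\mm),L(\mm))\neq0,\\
L(\mm)\text{ has a non-zero scalar vector}\iff\tau(\mm)\text{ is trivial}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:length}
A finitely generated Klyachko module of type $r$ with a generalized infinitesimal character has finite length. Its composition factors are of the form $L(\mm)$.
\end{lemma}

\begin{proof}
Let $N\neq0$ be a Klyachko module with generalized infinitesimal character $\chi$. By Engel's theorem $N^\fu\ne0$. The algebra $\cZ(\fm)$ is finite over the Harish-Chandra image of $\cZ$. So it acts on $N^\fu$ through a finite-dimensional quotient, with characters in a finite set depending only on $\chi$. Thus $N^\fu$ contains some $S(\mm)$, with $\mm$ a matching of $\chi$. If $N$ is irreducible, this gives $N\simeq L(\mm)$.

Each $z$-eigenspace of $\Delta(\mm)$ is the tensor product of $S(\mm)$ with a finite-dimensional module, so it has finite length over $\fm$. By the first paragraph, each non-zero subquotient of $\Delta(\mm)$ has a $z$-eigenvalue in a fixed finite set. Hence $\Delta(\mm)$ has finite length.

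Finally, filter a finite-dimensional $\fh$-stable generating space of $N$ so that $\fu$ kills the quotients. This gives a finite filtration of $N$ whose quotients are generated by finitely many $\fu$-invariant vectors. Those vectors generate an $\fm$-module of finite length. So $N$ has a finite filtration by quotients of modules $\Delta(\mm)$.
\end{proof}

Let $\cC_r$ be the category of Klyachko modules of type $r$ and finite length. By triangularity with respect to the $z$-grading, the classes $[\Delta(\mm)]$ form a basis of its Grothendieck group.

\subsection{Translation functors}

Let $V_\iota=\cc^n$ be the standard representation attached to $\iota\in\Sigma$. Let $N$ have generalized infinitesimal character $\chi$. By \cite{Ko1}, the generalized infinitesimal characters in $N\otimes V_\iota$ arise by increasing one entry of $\chi^\iota$ by $1$.

For $x=(\iota,a)\in\Sigma\times\cc$, let $T_xN$ be the summand in which an entry $a$ has become $a+1$. Let $T_x'N$ be the summand of $N\otimes V_\iota^\vee$ in which an entry $a+1$ has become $a$. These functors are exact and biadjoint. They act on Casselman--Wallach representations and on $\cC_r$.

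\begin{lemma}\label{lem:commute}
\begin{enumerate}[(i)]
\item The ideal $\Ann(T_xN)$ depends only on $\Ann N$.
\item $\cK_r(T_x\pi)\simeq T_x\cK_r(\pi)$ and $\cK_r(T'_x\pi)\simeq T'_x\cK_r(\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ideal $J=\Ann(N\otimes V_\iota)$ is the kernel of
\[
\cU\to(\cU/\Ann N)\otimes\operatorname{End}(V_\iota).
\]
The projection onto $T_xN$ is given by an idempotent $e\in\cZ/(\cZ\cap J)$. So $\Ann(T_xN)=\{u:ue\in J\}$, which proves (i).

Let $V$ be $V_\iota$ or $V_\iota^\vee$. With the transposed action we have $(\pi\otimes V)^*=\pi^*\otimes V$. Clearly $\Gamma_r(\pi^*)\otimes V\subset\Gamma_r(\pi^*\otimes V)$. Conversely, the image of the contraction $\Gamma_r(\pi^*\otimes V)\otimes V^\vee\to\pi^*$ is a Klyachko module, which gives the opposite inclusion. Decomposing under $\cZ$ proves (ii).
\end{proof}

For $c\in\cc/\zz$ let $W_c$ be the vector space with basis $\{e_a:a\in c\}$. Put
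\[
W=\bigoplus_cW_c,\qquad \Lambda=\bigoplus_c\textstyle\bigwedge^2W_c.
\]
Let $R$ be the complexification of the ring in (L1) for $D=F$. Let $R_r$ be the complexified Grothendieck group of $\cC_r$.

\begin{lemma}\label{lem:K}
There are isomorphisms
\[
R\simeq\begin{cases}\Sym(W\oplus W\oplus\Lambda)&F=\rr,\\ \Sym\big(\bigoplus_cW_c\otimes W_c\big)&F=\cc,\end{cases}
\qquad
R_r\simeq\bigotimes_{\iota\in\Sigma}\big(\Sym^rW\otimes\Sym^k\Lambda\big).
\]
Under them, infinitesimal characters correspond to weights. The functors $T_{(\iota,a)}$ and $T'_{(\iota,a)}$ act as the elements $e_a\mapsto e_{a+1}$ and $e_{a+1}\mapsto e_a$ of the copy of $\mathfrak{gl}(W)$ indexed by $\iota$.
\end{lemma}

\begin{proof}
Restricting the standard representation to a parabolic subgroup shows that $T_x$ and $T'_x$ are derivations of the rings in (L1). It is therefore enough to examine generators.

For $F=\cc$ the generators are the characters $z^a\bar z^{a'}$ with $a-a'\in\zz$. We send them to $e_a\otimes e_{a'}$.

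For $F=\rr$, the characters with differential in $c$ form two orbits under multiplication by the character $y\mapsto y$. They give two copies of $W_c$. Fix a character $\omega_c$ of $G_2$ whose infinitesimal character has entries in $c$. For $a,a'\in c$ with $a'-a>0$, let $f(a,a')$ be the twist by $\omega_c$ of an irreducible algebraic representation, chosen to have infinitesimal character $\{a,a'\}$.

There is exactly one twisted discrete series with this infinitesimal character, and its class plus $[f(a,a')]$ is a product of two characters. So the $f(a,a')$ may replace the discrete series as generators. By the Clebsch--Gordan rule they transform like $e_a\wedge e_{a'}$.

The same rule identifies the Grothendieck group of $GL(k,\hh)$ with $\Sym^k\Lambda$. By Kostant's tensor product formula, the class of the $\mathfrak{gl}_r(\cc)$-module $Y_\chi$ transforms like $\prod_{a\in\chi}e_a\in\Sym^rW$. Finally, by the tensor identity, induction from $\fm\oplus\fu$ commutes with tensoring by $V_\iota$ and $V_\iota^\vee$ on Grothendieck groups. This gives the formula for $R_r$.
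\end{proof}

\begin{lemma}[Chuang--Rouquier]\label{lem:CR}
Let $N$ be an irreducible object of $\cC_r$ or an element of $\Irr(G_n)$. Let $m$ be maximal with $T_x^mN\neq0$. Then
\[
T_x^mN\simeq N_1^{\oplus m!}
\]
with $N_1$ irreducible. Moreover $N$ is both a subobject and a quotient of $(T_x')^mN_1$, and $N$ is determined by $x$, $m$ and $N_1$.
\end{lemma}

\begin{proof}
The pair $(T_x,T_x')$ is an $\mathfrak{sl}_2$-categorification, by the construction of \cite[\S7.4]{CR}. Indeed, comparing Casimir eigenvalues shows that $T_xN$ is a generalized eigenspace of $\sum E_{ij}\otimes E_{ji}$ on $N\otimes V_\iota$, with eigenvalue $a$ plus a constant. This operator and the flip of $V_\iota\otimes V_\iota$ satisfy the degenerate affine Hecke relations. By Lemma \ref{lem:K}, the induced action on the Grothendieck group is a locally finite $\mathfrak{sl}_2$-action in which irreducible classes are weight vectors.

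In such a categorification $T_x^m$ is a sum of $m!$ copies of a divided power. By \cite[Proposition 5.20]{CR}, the largest non-zero divided power sends an irreducible object to an irreducible one. By the same proposition, every non-zero divided power of $T_x$ or $T_x'$ applied to an irreducible object has irreducible socle. Biadjointness now gives the last sentence of the lemma.
\end{proof}

\section{Extremal representations}

Choose a representative $b_c$ of each class $c\in\cc/\zz$, and order each class in the obvious way. An infinitesimal character is \emph{bounded} if each entry $a\in c$ satisfies $a\le b_c$. Any given infinitesimal character is bounded for a suitable choice of the $b_c$.

A module with bounded infinitesimal character is \emph{extremal} if it is killed by all $T_{(\iota,a)}$ with $a\in c$ and $a<b_c$. Its class is then a highest weight vector in the polynomial representation obtained from Lemma \ref{lem:K} by replacing $W_c$ with the span of $e_{b_c},e_{b_c-1},\dots$. A highest weight $\lambda$ in the class $c$ corresponds to the union of the segments
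\[
\{b_c-m+1,\dots,b_c\},
\]
where $m$ runs over the column lengths of $\lambda$.

Write $S_\lambda$ for the Schur functors. We have the Cauchy and Littlewood decompositions
\[
\Sym(E\otimes E')=\bigoplus_\lambda S_\lambda E\otimes S_\lambda E',\qquad
\Sym({\textstyle\bigwedge^2}E)=\bigoplus_{\text{all columns of $\lambda$ even}}S_\lambda E.
\]
A diagram $\lambda$ has exactly one horizontal strip whose removal leaves only even columns. Pieri's rule therefore gives
\begin{equation}\label{eq:model}
\Sym^rE\otimes\Sym({\textstyle\bigwedge^2}E)=\bigoplus_{\lambda\text{ has $r$ odd columns}}S_\lambda E .
\end{equation}
Applying Pieri's rule once more, $S_\lambda E$ occurs in $\Sym(E\oplus E\oplus\bigwedge^2E)$ with multiplicity $\prod_j(d_j+1)$, where $d_j$ is the number of columns of length $j$.

Call a character of $G_m$ \emph{aligned} if, for some $c$, its infinitesimal character is $\{b_c-m+1,\dots,b_c\}$ at every $\iota$. For given $c$ and $m$ there is one such character if $F=\cc$, and there are two if $F=\rr$.

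\begin{proposition}\label{prop:extremal}
\begin{enumerate}[(i)]
\item Products of aligned characters are irreducible. They are exactly the extremal elements of $\Irr(G_n)$.
\item For a given $\chi$ there is at most one extremal irreducible Klyachko module with infinitesimal character $\chi$. Its type is the number of segments of odd length in $\chi^\iota$, for any $\iota$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (ii) follows from Lemma \ref{lem:K} and \eqref{eq:model}, because distinct irreducible classes are linearly independent.

An aligned character is extremal. By the derivation property, so is any product $\Pi$ of aligned characters, and so are its constituents. Let $I(\Pi)$ be the product of the standard modules of the factors, and let $J(\Pi)$ be its Langlands constituent. By (L2), $[\Pi]-[I(\Pi)]$ is a combination of standard classes of smaller norm. Hence $J(\Pi)$ occurs in $\Pi$ exactly once, and all other constituents of $\Pi$ have exponents of smaller norm.

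Different multisets of aligned characters give different $J(\Pi)$. Fix an infinitesimal character. The multiplicities computed above show that the number of these multisets equals the dimension of the space of highest weight vectors of that weight in $R$. So the $J(\Pi)$ exhaust the extremal irreducible representations.

All $J(\Pi)$ with a given infinitesimal character have the same exponents, namely the real parts of its entries. Thus $\Pi$ has no constituent of smaller norm, and $\Pi=J(\Pi)$.
\end{proof}

Let $N$ be irreducible with bounded infinitesimal character. If $N$ is not extremal, apply Lemma \ref{lem:CR} with some $x=(\iota,a)$, $a<b_c$, for which $T_xN\ne0$. Then $N_1$ again has bounded infinitesimal character, and the sum of the entries has increased by a positive integer. Repeating this, we reach an extremal object in finitely many steps. We call such a sequence
\[
N=N_0,\ N_1,\ \dots,\ N_l
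\]
a \emph{raising sequence}.

\begin{corollary}\label{cor:inj}
Two irreducible Klyachko modules with the same annihilator have the same type and are isomorphic.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:commute}(i), they have raising sequences with the same $x$ and $m$ at every step. By Proposition \ref{prop:extremal}(ii), the last terms have the same type and are isomorphic. By Lemma \ref{lem:CR}, so are the first terms.
\end{proof}

For type $r=0$, this says that irreducible representations of $GL(k,\hh)$ are determined by their annihilators; compare \cite{Ga}.

\section{Induced representations with Klyachko models}

The algebra $\cZ(\fm)$ acts on the $U$-invariant functionals on any smooth representation of $P$. We say that such a functional has \emph{$M$-character} $(\chi_1,\chi_2)$ if $\cZ(\fm)$ acts on it by the infinitesimal character $(\chi_1,\chi_2)$ twisted by $\delta_P^{1/2}$. Generalized $M$-characters are defined in the same way.

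We first construct scalar forms. The case $r=0$ is the input that we take from \cite{GOSS}.

\begin{proposition}\label{prop:exist}
Let $\delta_i$ be a unitary square-integrable representation of $G_{d_i}$, for $1\le i\le l$. For $s\in\cc^l$ put
\[
\Pi(s)=\nu^{s_1}U(\delta_1,t_1)\times\dots\times\nu^{s_l}U(\delta_l,t_l),\qquad r=\sum_{t_i\text{ odd}}d_i .
\]
For every $s$, the representation $\Pi(s)$ has a scalar form of type $(r,2k)$ with $M$-character $(\chi_1,\chi_2)$. Here $\chi_1$ is the union of the infinitesimal characters of the $\nu^{s_i+(1-t_i)/2}\delta_i$ with $t_i$ odd, and $\chi_2$ is the rest of the infinitesimal character of $\Pi(s)$.
\end{proposition}

\begin{proof}
For even $t_i$ put $\sigma_i=\nu^{s_i}U(\delta_i,t_i)$. For odd $t_i$ put
\[
\rho_i=\nu^{s_i+(1-t_i)/2}\delta_i,\qquad \sigma_i=\nu^{s_i+1/2}U(\delta_i,t_i-1),
\]
omitting $\sigma_i$ if $t_i=1$. The representation $U(\delta,t)$ is the unique irreducible subrepresentation of $\nu^{(1-t)/2}\delta\times\dots\times\nu^{(t-1)/2}\delta$. So for odd $t_i$ we have an embedding $\nu^{s_i}U(\delta_i,t_i)\hookrightarrow\rho_i\times\sigma_i$.

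Let $\rho(s)$ and $\sigma(s)$ be the products of the $\rho_i$ and of the $\sigma_i$. We realize all families in the compact picture. The word \emph{generic} means outside a countable union of proper analytic subsets of $\cc^l$.

Move each $\rho_j$ to the left of all $\sigma_i$ with $i<j$, using standard intertwining operators. These are meromorphic in $s_i-s_j$ and generically invertible \cite[Ch.~10]{Wa}. We obtain a meromorphic family of generically injective maps
\[
\Pi(s)\to\rho(s)\times\sigma(s).
\]
Evaluation at the identity then gives generically non-zero $P$-maps
\[
A_s:\Pi(s)\to\delta_P^{1/2}\otimes\big(\rho(s)\,\widehat\otimes\,\sigma(s)\big).
\]
For generic $s$ both $\rho(s)$ and $\sigma(s)$ are irreducible \cite{SV}, so $A_s$ has dense image.

The Jacquet integral is a non-zero holomorphic family $\lambda_s$ of Whittaker functionals on $\rho(s)$ \cite[Theorem 15.4.1]{Wa}. By \cite{GOSS}, each $U(\delta,2j)$ has a non-zero functional invariant under the symplectic group. As recalled there, the theorem of Carmona--Delorme \cite{CD} then gives a non-zero meromorphic family $\ell_s$ of $Sp(2k)$-invariant functionals on $\sigma(s)$. Therefore
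\[
\xi_s=(\lambda_s\otimes\ell_s)\circ A_s
\]
is a meromorphic family which, for generic $s$, is a scalar form with the stated $M$-character.

Given $s^0$, restrict $\xi_s$ to a line through $s^0$ on which it is meromorphic and not identically zero. Take the leading Laurent coefficient at $s^0$. It is non-zero, and it is continuous by the Banach--Steinhaus theorem. The equivariance and the $\cZ(\fm)$-equations pass to the limit, because the action depends holomorphically on $s$.
\end{proof}

For the rest of this section let
\[
\Pi=\eta_1\times\dots\times\eta_t,
\]
where $\eta_i$ is an aligned character of $G_{m_i}$. Since $\Pi$ is irreducible, we may assume $m_1\le\dots\le m_t$. Let $r$ be the number of odd $m_i$. Let $\chi_1$ consist of the lowest entries of the segments of odd length, and let $\chi_2$ consist of all remaining entries. By Proposition \ref{prop:exist}, $\Pi$ has a scalar form with $M$-character $(\chi_1,\chi_2)$.

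\begin{proposition}\label{prop:bound}
The $(H_{r,2k},\phi_{r,2k})$-equivariant functionals on $\Pi$ with generalized $M$-character $(\chi_1,\chi_2)$ form a space of dimension at most one.
\end{proposition}

\begin{proof}
For a smooth Fr\'echet representation $\varpi$ of $P$, let $\cD(\varpi)$ be the space of continuous functionals with these two properties. The functor $\cD$ is left exact. We bound $\dim\cD(\Pi)$ by the Bruhat filtration. For this filtration, and for coinvariants of Schwartz inductions, see \cite{CHM,CS}.

\emph{The graded pieces.} Let $Q$ be the parabolic subgroup of type $(m_1,\dots,m_t)$. The $P$-orbits on $Q\backslash G_n$ are indexed by tuples $(r_i)$ with $0\le r_i\le m_i$ and $\sum r_i=r$. Write $F^{m_i}=A_i\oplus B_i$, where $A_i$ is spanned by the first $r_i$ basis vectors. The orbit has a permutation representative $w$ for which $wPw^{-1}$ is the stabilizer of $\bigoplus A_i$. The normal space at this point is $\bigoplus_{i<l}\Hom_F(A_i,B_l)$. So the complexified conormal space is
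\[
C=\bigoplus_{\iota\in\Sigma}\ \bigoplus_{i<l}A_i^\iota\otimes(B_l^\iota)^\vee ,
\]
where the superscript $\iota$ denotes extension of scalars along $\iota$.

The graded pieces of the filtration are indexed by an orbit and an integer $j\ge0$. They are the spaces of Schwartz sections, over the orbit, of the inducing line bundle tensored with the bundle attached to $\Sym^jC$. Distributions on $Q\backslash G_n$ have finite order, so $\dim\cD(\Pi)$ is at most the sum of $\dim\cD$ over these pieces.

A $U$-invariant functional on a piece factors through integration along the $U$-orbits. The target is a representation of $M$ induced from a finite-dimensional representation of the parabolic subgroup $M\cap w^{-1}Qw$. Filtering the latter, we obtain a finite filtration of the target by representations
\begin{equation}\label{eq:piece}
\delta_P^{1/2}\otimes\big((\alpha_1\times\dots\times\alpha_t)\,\widehat\otimes\,(\beta_1\times\dots\times\beta_t)\big).
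\end{equation}
Here $\bigotimes_i(\alpha_i\otimes\beta_i)$ runs over some of the irreducible constituents of
\[
\bigotimes_i(\eta_i'\otimes\eta_i'')\otimes\Sym^jC ,
\]
and $\eta_i'\otimes\eta_i''$ is the normalized Jacquet module of $\eta_i$ for $GL(A_i)\times GL(B_i)$. The modular characters are those of the usual geometric lemma. Thus the character $\eta_i'$ carries the lowest $r_i$ entries of the $i$-th segment, and $\eta_i''$ carries the others.

\emph{Only one piece contributes.} Suppose $\cD$ is non-zero on \eqref{eq:piece}. Then $\alpha_1\times\dots\times\alpha_t$ has a Whittaker functional. As the $\alpha_i$ are finite-dimensional, this forces $r_i\le1$ for all $i$. Furthermore, the two products in \eqref{eq:piece} have infinitesimal characters $\chi_1$ and $\chi_2$.

Let $p_i$ and $q_i$ be the total degrees of our constituent in the spaces $A_i^\iota$ and $(B_i^\iota)^\vee$ respectively. If $q_i>0$, then at some $\iota$ the lowest entry of $\beta_i$ is strictly below that of $\eta_i''$. We claim that
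\[
p_i=q_i=0,\qquad r_i=1\iff m_i\text{ is odd}.
\]

We argue by descending induction on $i$. In $C$, the space $A_i$ is paired only with $B_l$ for $l>i$. By induction these $q_l$ vanish, so $p_i=0$. Remove from $\chi_1$ and $\chi_2$ the entries contributed by the indices $l>i$. What remains is the pair $(\chi_1',\chi_2')$ attached to $\eta_1\times\dots\times\eta_i$.

Let $a$ be the lowest entry of the $i$-th segment, and let $c$ be its class. All segments in $c$ end at $b_c$, and the $i$-th is a longest one among those that remain.
\begin{itemize}
\item Suppose $m_i$ is odd. Then all entries of $\chi_2'$ in $c$ exceed $a$. This forces $r_i=1$, and then $q_i=0$.
\item Suppose $m_i$ is even. Then all entries of $\chi_1'$ in $c$ exceed $a$. Since $p_i=0$, this forces $r_i=0$. All entries of $\chi_2'$ in $c$ are at least $a$, so $q_i=0$.
\end{itemize}
This proves the claim. Hence only one orbit contributes, with $j=0$, and it gives a single representation \eqref{eq:piece}.

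In that representation the first factor is a principal series. Its space of continuous Whittaker functionals is one-dimensional \cite{Ko2,CHM}. The second factor is a product of aligned characters, so it is irreducible by Proposition \ref{prop:extremal}. Its space of $Sp(2k)$-invariant functionals has dimension at most one by \cite{AS,Sa}. Therefore $\dim\cD(\Pi)\le1$.
\end{proof}

\begin{corollary}\label{cor:base}
The module $\cK_r(\Pi)$ is irreducible, and $\cK_{r'}(\Pi)=0$ for $r'\ne r$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:commute}(ii), each $\cK_{r'}(\Pi)$ is extremal. By Lemma \ref{lem:length}, it is a union of submodules of finite length. Proposition \ref{prop:extremal}(ii) shows that it vanishes for $r'\ne r$. It also shows that all irreducible subquotients of $\cK_r(\Pi)$ are isomorphic to a single $L(\mm)$.

The scalar form of Proposition \ref{prop:exist} generates a non-zero submodule. Its image in an irreducible quotient of that submodule is non-zero. So $S(\mm)=L(\mm)^\fu$ contains a non-zero scalar vector with $M$-character $(\chi_1,\chi_2)$.

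Let $N\subset\cK_r(\Pi)$ be a submodule of finite length $d$. Let $N'\subset N$ be the generalized eigenspace of $z$ for its eigenvalue on $S(\mm)$. This is the lowest eigenvalue in $N$, so $\fu N'=0$. As an $\fm$-module, $N'$ has $d$ composition factors, all equal to $S(\mm)$.

Taking $\fs$-invariants and taking $(\fn,\phi)$-eigenvectors are both exact here. Hence $N'$ contains $d$ linearly independent scalar vectors, all with generalized $M$-character $(\chi_1,\chi_2)$. Proposition \ref{prop:bound} gives $d\le1$.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}

Let $\pi\in\Irr(G_n)$. Choose the $b_c$ so that its infinitesimal character is bounded, and take a raising sequence $\pi=\pi_0,\dots,\pi_l$. By Proposition \ref{prop:extremal}, $\pi_l$ is a product of aligned characters, say of $G_{m_1},\dots,G_{m_t}$.

By Lemma \ref{lem:CR}, each of $\pi_i$ and $\pi_{i+1}$ occurs in the tensor product of the other with a finite-dimensional representation. So all the $\pi_i$ have the same annihilator variety, and
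\[
\vv(\pi)=\vv(\pi_l)=(m_1,\dots,m_t).
\]
By Corollary \ref{cor:base}, $\cK_r(\pi_l)$ is irreducible for $r=r(\pi)$ and zero otherwise.

Consider a step $T_x^m\pi_i\simeq\pi_{i+1}^{\oplus m!}$ of the sequence. The representation $\pi_i$ is a quotient of $(T_x')^m\pi_{i+1}$. Lemma \ref{lem:commute}(ii) therefore gives
\begin{equation}\label{eq:step}
\cK_r(\pi_i)\hookrightarrow(T_x')^m\cK_r(\pi_{i+1}),\qquad
T_x^m\cK_r(\pi_i)\simeq\cK_r(\pi_{i+1})^{\oplus m!}.
\end{equation}
By descending induction, $\cK_r(\pi_i)$ has finite length, and it is non-zero exactly when $r=r(\pi)$.

Now let $r=r(\pi)$. By Lemma \ref{lem:ann}, every irreducible submodule of $\cK_r(\pi_i)$ has annihilator $\Ann\pi_i$. By Corollary \ref{cor:inj}, there is only one irreducible Klyachko module with this annihilator. Call it $L_i$. Any other composition factor is killed by $\Ann\pi_i$, so its annihilator is strictly larger.

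Let $\mu_i\ge1$ be the multiplicity of $L_i$ in $\cK_r(\pi_i)$. By Lemma \ref{lem:commute}(i), $m$ is also the largest integer with $T_x^mL_i\neq0$, and $T_x^mL_i$ has annihilator $\Ann\pi_{i+1}$. Lemma \ref{lem:CR} then gives
\[
T_x^mL_i\simeq L_{i+1}^{\oplus m!}.
\]
Since $T_x$ is exact, \eqref{eq:step} implies $m!\,\mu_i\le m!\,\mu_{i+1}$. As $\mu_l=1$, we get $\mu_0=1$. All irreducible submodules of $\cK_r(\pi)$ are isomorphic to $L_0$, so there is only one. This proves Theorem \ref{thm:B}.

Define $\mm_\pi$ by $L_0=L(\mm_\pi)$. It depends only on $\Ann\pi$. Parts (i) and (ii) of Theorem \ref{thm:A} follow from Theorem \ref{thm:B}, \eqref{eq:forms} and \eqref{eq:lowest}.

For part (iii), recall that every irreducible unitary representation is a product of twists of representations $U(\delta,t)$; see \cite{Vo2,BR}. So $\pi$ is one of the representations in Proposition \ref{prop:exist}, and it has a scalar form. By part (i), this form has $r=r(\pi)$. This proves Theorem \ref{thm:A}. \qed

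\begin{corollary}\label{cor:max}
Suppose that $\Ann\pi$ is a maximal ideal. Then $\cK_{r(\pi)}(\pi)\simeq L(\mm_\pi)$. In particular, $\pi$ has a scalar Klyachko form if and only if every pair in $\mm_\pi$ is of the form $(a,a+1)$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{thm:B} with \eqref{eq:forms} and \eqref{eq:lowest}.
\end{proof}

\begin{remark}
Theorem \ref{thm:B} cannot be strengthened to irreducibility of $\cK_{r(\pi)}(\pi)$, even for unitary $\pi$. Let $F=\cc$ and
\[
\pi=\eta\times(\eta'\circ{\det}_2),\qquad \eta(y)=\bar y/y,\quad \eta'(y)=y/(y\bar y)^{1/2}.
\]
This is an irreducible unitary representation of $G_3$ with $\vv(\pi)=(2,1)$. Evaluation at the identity is a scalar form of type $(1,2)$. It is an eigenvector for $\fm\oplus\fu$, and its eigenvalue is zero on the holomorphic copy of $\fm\oplus\fu$. So the module it generates has an irreducible quotient on which the holomorphic copy of $\mathfrak{gl}_3(\cc)$ acts trivially. The annihilator of that quotient is strictly larger than $\Ann\pi$.
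\end{remark}

\end{document}
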